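\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mss}{\mu^n_{\rm ss}}

\begin{document}

\title[Critical fluctuations at a dynamical phase transition]
{Critical fluctuations at the dynamical phase transition of the
weakly asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the weakly asymmetric simple exclusion process on a ring of
$n$ sites, biased by its time-integrated current. Bodineau and Derrida
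computed the bias at which the flat density profile becomes linearly
unstable. We prove that, for every density and every field, the
dynamical phase transition takes place exactly there. In the whole
homogeneous phase we establish the finite-size correction to the
cumulant generating function predicted by Appert-Rolland, Derrida,
Lecomte and van Wijland. In a window of width $n^{-2/3}$ around the
transition, the next correction is $n^{-1/3}$ times the top eigenvalue
of a planar quartic oscillator. Under the stationary state of the
biased dynamics, the first Fourier mode of the density, scaled by
$n^{2/3}$, then has a non-Gaussian limit, given by the square of the
ground state of that oscillator.
\end{abstract}

\maketitle

\section{Introduction}

A diffusive system which is made to carry an atypical current for a
long time may do so by breaking translation invariance. Such dynamical
phase transitions were discovered in \cite{BD,BDGJL}. They occur even
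in one dimension and for nearest-neighbor dynamics. As for any phase
transition, one would like to locate it and to describe the
fluctuations at the critical point.

The standard example is the weakly asymmetric exclusion process on a
ring. Bodineau and Derrida \cite{BD} found the threshold at which the
flat profile loses its linear stability. This does not exclude an
earlier, discontinuous transition, although simulations \cite{EGH}
show none. Appert-Rolland, Derrida, Lecomte and van Wijland \cite{ADLW}
predicted a universal finite-size correction to the cumulant generating
function of the current, which becomes singular at that threshold.
Bethe ansatz computations \cite{PM,Si} support these predictions. For a
related transition in open systems, Baek, Kafri and Lecomte \cite{BKL}
derived from a Landau theory a critical window of width $n^{-2/3}$,
governed by an anharmonic oscillator.

Less has been proved. Bertini, Gabrielli and Landim \cite{BGL}
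established the large deviation principle for the time-averaged
current, and the existence of a transition for large fields. Dagallier
\cite{Da}, building on \cite{BDa}, obtained the Gaussian fluctuations
of the biased dynamics in a part of the homogeneous phase. We know of
no proof of the position of the transition or of the finite-size
formula up to it, and of no rigorous result on the critical
fluctuations.

This paper settles these three questions, for all densities and
fields. The transition occurs at the threshold of \cite{BD}, and the
formula of \cite{ADLW} holds up to it. In the critical window the
density field reduces to a single Fourier mode, whose law we identify.

A similar reduction appears in the work of Cardoso, Landim and Tsunoda
\cite{CLT} on the critical stationary state of a reaction--diffusion
process, which relies in turn on \cite{DL}. There, an unknown
stationary state is compared with a reference measure tilted by a
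function of the slow variable. The fast variables are removed by
conditioning on the number of particles and applying the logarithmic
Sobolev inequality for the exclusion process. What remains is a
low-dimensional problem with a quartic potential. We use this
conditioning argument in Lemma \ref{repl}, and have the first Fourier
mode as the slow variable.

The main difficulty is that we need an eigenvalue of order $n$, for a
non-reversible operator, with an error $o(n^{-1/3})$. The logarithmic
Sobolev argument disposes of the macroscopically non-flat profiles.
Near the flat profile we construct tilts which solve the eigenvalue
equation pointwise to the required precision. They are Legendre
transforms whose local part solves a Riccati equation. This cancels the
microscopic fluctuations of the mobility and leaves a polynomial
problem, which we put in normal form. The construction is related to
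G\"artner's transformation \cite{Ga} and to the auxiliary profile in
the large deviation functionals of \cite{DLS,ED}.

Section \ref{sec:model} introduces the model and states the results.
They are proved in Section \ref{sec:pf} from two propositions. The one
on macroscopic profiles is proved in Section \ref{sec:lsi}, and the
tilts are constructed in Section \ref{sec:tilt}.

\section{Model and results}\label{sec:model}

Let $\T_n=\mathbb Z/n\mathbb Z$, and let $\Omega_n$ be the set of
configurations $\eta\in\{0,1\}^{\T_n}$ with $N_n$ particles. We assume
that $\rho:=N_n/n\to\rho_*\in(0,1)$, and we put
\[
\chi(t)=t(1-t),\qquad \sigma=\chi(\rho),\qquad \sigma_*=\chi(\rho_*).
\]
Denote by $\eta^x$ the configuration obtained by exchanging $\eta_x$
and $\eta_{x+1}$. Let $\xi_x=\eta_x-\eta_{x+1}$ and
$\nabla_xf(\eta)=f(\eta^x)-f(\eta)$. The exclusion process with field
$E\in\R$ is generated by
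\[
L_Ef=n^2\sum_{x\in\T_n}e^{E\xi_x/n}\,\nabla_xf .
\]
Let $nQ_t$ be the number of jumps to the right minus the number of
jumps to the left up to time $t$. For $\lambda\in\R$, the limit
\[
\Lambda_n=\lim_{t\to\infty}t^{-1}\log\mathbb E\big[e^{\lambda Q_t}\big]
\]
is the principal eigenvalue of
\[
\mc L_nf(\eta)=n^2\sum_x\xi_x^2\big\{e^{(E+\lambda)\xi_x/n}f(\eta^x)
-e^{E\xi_x/n}f(\eta)\big\}.
\]
Let $\mss$ be the normalized product of the left and right principal
eigenvectors. This is the stationary state of the biased dynamics: it
is the limit, as $t,T-t\to\infty$, of the law of $\eta(t)$ under the
path measure weighted by $e^{\lambda Q_T}$. We use the parameters
\[
b=E+\lambda,\qquad \gamma=E^2-b^2 .
\]
The flat profile gives the value $-\sigma_*\gamma$ for $\lim\Lambda_n/n$,
and it is linearly unstable when $\sigma_*\gamma>\pi^2$ \cite{BD}.

\begin{theorem}\label{t1}
Fix $E,\lambda\in\R$. If $\sigma_*\gamma\le\pi^2$, then
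$\lim_n\Lambda_n/n=-\sigma_*\gamma$. If $\sigma_*\gamma>\pi^2$, then
$\liminf_n\Lambda_n/n>-\sigma_*\gamma$.
\end{theorem}

The second result is the formula of \cite{ADLW}. For $t\le\pi^2$ let
\[
\mc F(t)=\sum_{k\ge1}\big\{4\pi^2k^2-4\pi k\sqrt{\pi^2k^2-t}-2t\big\}.
\]

\begin{theorem}\label{t2}
Fix $E,\lambda\in\R$ with $\sigma_*\gamma<\pi^2$. Then
\[
\Lambda_n=-(n+1)\sigma\gamma+\mc F(\sigma\gamma)+o(n^{-1/3}).
\]
\end{theorem}

We turn to the critical window. Let $E=E_n$ and $\lambda=\lambda_n$ be
convergent sequences such that, for a fixed $\theta\in\R$,
\begin{equation}\label{window}
\sigma\gamma=\pi^2(1+\theta n^{-2/3}).
\end{equation}
Let $b_*=\lim b$, and consider on $L^2(\mathbb C)=L^2(\R^2)$ the operator
\[
\mc A=2\pi^2\sigma_*\Delta+\frac{2\pi^2\theta}{\sigma_*}|Z|^2
-\Big(\frac{\pi^2}{2\sigma_*^3}+\frac{2b_*^2}{\sigma_*}\Big)|Z|^4 .
\]
Denote by $\mf e_*$ its largest eigenvalue and by $\varphi_*$ the
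corresponding positive normalized eigenfunction.

\begin{theorem}\label{t3}
Under \eqref{window},
\[
\Lambda_n=-(n+1)\sigma\gamma+\mc F(\pi^2)+\mf e_*\,n^{-1/3}+o(n^{-1/3}).
\]
Moreover, under $\mss$, the variable
$Z_n=n^{-2/3}\sum_x\eta_xe^{-2\pi ix/n}$ converges in distribution to a
complex random variable $Z_*$ with density $\varphi_*^2$.
\end{theorem}

On this scale the other modes vanish.

\begin{corollary}\label{cor}
Assume \eqref{window}, and let $J$ be a smooth real function on
$\T=\R/\mathbb Z$. Under $\mss$, the variable
$n^{-2/3}\sum_xJ(x/n)(\eta_x-\rho)$ converges in distribution to
$2\operatorname{Re}\big(Z_*\int_\T J(y)e^{2\pi iy}dy\big)$.
\end{corollary}

\begin{remark}
For $b=0$, $\mc L_n$ is a multiple of the generator of the symmetric
exclusion process biased by its number of jumps. The theorems thus
cover the transition studied in \cite{LGW}. We do not describe the
phase $\sigma_*\gamma>\pi^2$, in which travelling waves are expected.
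\end{remark}

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}\label{sec:pf}

Let $\nu$ be the uniform measure on $\Omega_n$ and $a_x=\xi_x^2/2$. For
$m,\gamma\in\R$, set $\mc G_m=L_m-\gamma\sum_xa_x$. Since $\sum_x\xi_x=0$,
\begin{equation}\label{Gm}
\mc G_mf(\eta)=n^2\sum_x\xi_x^2\big\{e^{m\xi_x/n}f(\eta^x)
-\cosh(m/n)f(\eta)\big\}-\gamma\sum_xa_xf(\eta).
\end{equation}
Hence $\mc L_n-\mc G_b$ is the multiplication by a function of order
$1/n$. It is therefore enough to study $\mc G_b$, with $b$ and $\gamma$
as independent parameters. We write $\Lambda[\cdot]$ for principal
eigenvalues.

The operator $\mc G_0$ is symmetric in $L^2(\nu)$. If
$t_x(\eta^x)=-t_x(\eta)$, the inequality
$2f(\eta)f(\eta^x)\le e^{t_x}f(\eta)^2+e^{-t_x}f(\eta^x)^2$ gives
\begin{equation}\label{amgm}
\nu(fL_0f)\le n^2\sum_x\nu\big(f^2(e^{t_x}-1)\big).
\end{equation}
In particular, $\nu(f\mc G_0f)\le\nu(f^2\,\mc G_0\psi/\psi)$ for every
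$\psi>0$.

For $f:\T_n\to\R$, let $\av f=n^{-1}\sum_xf_x$, $\|f\|^2=\av{f^2}$, and
\[
(\partial f)_x=n(f_x-f_{x-1}),\quad (Mf)_x=\tfrac12(f_x+f_{x-1}),\quad
(Df)_x=\tfrac n2(f_{x+1}-f_{x-1}).
\]
Then $\av{\partial f\,Mg}=\av{g\,Df}=-\av{f\,Dg}$. Let
$(\Delta_nf)_x=n^2(f_{x+1}+f_{x-1}-2f_x)$. The height function $H$ of
$\eta$ is defined by $\partial H=\eta-\rho$ and $\av H=0$. We have
$\Delta_nH=-n\xi$, and the exchange at $x$ transforms $H$ into
$H-\xi_xd_x/n$, where $d_x=\mathbf 1_{\{x\}}-1/n$. With
$\varsigma=1-2\rho$,
\begin{equation}\label{binary}
(\partial H)^2=\sigma+\varsigma\,\partial H .
\end{equation}

Fix a scale $s\in[n^{-1/3},1]$, and put
\[
\hbar=1/(ns^3)\le1,\qquad \B_s=\{\eta:\|H\|\le s^{1/3}\}.
\]
We treat two regimes together.
\begin{itemize}
\item[(C)] $\sigma\gamma=\pi^2(1+\theta s^2)$ with $\theta$ bounded. The
slow space is spanned by $e_1=\sqrt2\cos(2\pi x/n)$ and
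$e_2=\sqrt2\sin(2\pi x/n)$, and is identified with $\R^2$. We set
$\Lambda^0=-(n+1)\sigma\gamma+\mc F(\pi^2)$.
\item[(S)] $\gamma\ne0$ is fixed and $\sigma_*\gamma<\pi^2$. The slow
space is $\{0\}$. We set $\Lambda^0=-(n+1)\sigma\gamma+\mc F(\sigma\gamma)$.
\end{itemize}
Let $H_1$ be the projection of $H$ on the slow space, $u$ its
coordinates, and $\zeta=H-H_1$. Let $H_2$ be the projection of $H$ on
the Fourier modes $\pm2$. For $z$ in the slow space, define
\[
V_m(z)=\frac{4\pi^4\theta}{\sigma}|z|^2-g_m|z|^4,\qquad
g_m=\frac{2\pi^6}{\sigma^3}+\frac{8\pi^4m^2}{\sigma}.
\]
A \emph{profile} is a smooth radial function $\Phi$ on the slow space
which is bounded together with all its derivatives. We associate to it
\[
\mc P_\Phi=\sigma|\nabla\Phi|^2+\hbar\sigma\Delta\Phi+V_m .
\]
In regime (S), $u=0$, $\Phi$ is a constant, and $\mc P_\Phi=V_m=0$.

A \emph{weight of size $A$} is a real function
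$F_x=\sum_{|k|\le4}\hat F_k(H_1,H_2)e^{2\pi ikx/n}$ whose coefficients
have derivatives of order $j=0,1,2$ bounded by $As^{-j}$ for
$\|H\|\le2s^{1/3}$. We set
\[
\mf M(F)=\av{\{\sigma+\varsigma\,\partial H-(\partial H_1)^2\}\,MF}.
\]
Constants may depend on $\rho_*$, on bounds for $|m|$ and $|\theta|$, on
$\gamma$ in regime (S), and on $\Phi$. They do not depend on $n$, $s$
or $\eta$.

The next result provides the tilts. It is proved in Section
\ref{sec:tilt}.

\begin{proposition}\label{p1}
There is $c_0>0$ with the following property. Let $\Phi$ be a profile,
and let $F$ be a weight of size $O(s^2)$, with $F=0$ unless $m=0$. There
are $s_0,C>0$ such that for $n^{-1/3}\le s\le s_0$ there exist positive
functions $\psi^\pm_\Phi$ on $\Omega_n$ which satisfy, on $\B_s$,
\begin{multline}\label{main}
\pm\Big\{\frac{\mc G_m\psi^\pm_\Phi}{n\psi^\pm_\Phi}+\av{aF}-\mf M(F)
-\frac{\Lambda^0}n-s^4\mc P_\Phi(u/s)\Big\}\\
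\le-c_0s^{6/5}\|\zeta\|^2+Cs^{1/10}(s^4+|u|^4).
\end{multline}
If $F=0$ and $\{\Phi\ge-1\}$ is bounded, the function
$\mf D=\hbar\log(\psi^-_\Phi/\psi^+_0)$ has the following properties on
$\B_s$.
\begin{itemize}
\item[(i)] If $\mf D\ge0$, then $\|\zeta\|\le Cs^{9/20}$ and
$|u|\le C(s+\|\zeta\|^2)$.
\item[(ii)] If $|u|\le Ks$ and $\|\zeta\|^2\le Ks^{14/5}$, then
$|\mf D-\Phi(u/s)|\le C_Ks^{2/3}$.
\end{itemize}
\end{proposition}

The second ingredient is proved in Section \ref{sec:lsi}.

\begin{proposition}\label{p2}
Assume that $\gamma$ converges and that $\lim\sigma\gamma\le\pi^2$. For
each $h>0$ there is $c>0$ such that, for large $n$ and all $f$ supported
in $\{\|H\|\ge h\}$,
\[
\nu(f\mc G_0f)\le-n(\sigma\gamma+c)\,\nu(f^2).
\]
\end{proposition}

We start with the lower bound for the eigenvalue.

\begin{lemma}\label{lower}
Let $\Phi$ be a profile such that $\{\Phi\ge-1\}$ is bounded. Let
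$\mf e\in\R$ and $0<c<\min\{1,\sup\Phi\}$. There is $s_1>0$ such that, if
$n^{-1/3}\le s\le s_1$ and
\begin{equation}\label{cond}
\mc P_\Phi-\mf e\ge c+e^{-(\Phi-c)_+/\hbar}(V_m-\mf e)_+
\quad\text{on }\{\Phi\ge-c\},
\end{equation}
then $\Lambda[\mc G_m]\ge\Lambda^*:=\Lambda^0+ns^4\mf e$.
\end{lemma}

\begin{proof}
Let $\psi=(\psi^-_\Phi-\psi^+_0)_+\mathbf 1_{\B_s}$. By the
Perron--Frobenius theorem, it suffices to show that $\psi\not\equiv0$
and that $\mc G_m\psi\ge\Lambda^*\psi$.

Choose $z$ with $\Phi(z)>c$. For small $s$, rounding gives a
configuration whose height is uniformly within $C/n$ of
$s(z_1e_1+z_2e_2)$. By (ii), $\psi>0$ at this configuration.

The inequality is clear where $\psi=0$. Let $\psi(\eta)>0$. By (i), all
the neighbors of $\eta$ belong to $\B_s$. It is thus enough to prove that
$(\mc G_m-\Lambda^*)(\psi^-_\Phi-\psi^+_0)\ge0$ at $\eta$. By (i) again,
$|u|^4\le C(s^4+s^2\|\zeta\|^2)$.

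If $\|\zeta\|^2\ge Ks^{14/5}$ with $K$ large, the term
$c_0s^{6/5}\|\zeta\|^2$ in \eqref{main} dominates $C(s^4+|u|^4)$. Then
$\mc G_m\psi^-_\Phi\ge\Lambda^*\psi^-_\Phi$ and
$\mc G_m\psi^+_0\le\Lambda^*\psi^+_0$, as required.

Otherwise $z=u/s$ is bounded. By (ii), $\Phi(z)\ge-c$ and
$\mf D\ge(\Phi(z)-c)_+$. Hence, by \eqref{main} and \eqref{cond},
\[
\frac{(\mc G_m-\Lambda^*)(\psi^-_\Phi-\psi^+_0)}{ns^4\psi^-_\Phi}
\ge\mc P_\Phi(z)-\mf e-e^{-\mf D/\hbar}(V_m(z)-\mf e)_+-Cs^{1/10}>0.
\qedhere
\]
\end{proof}

In regime (C), let $V_b^*$ be the limit of $V_b$ as $n\to\infty$. For a
smooth radial function $J$ with compact support in $\R^2$, let $\mf e(J)$
be the top eigenvalue of $\sigma_*\Delta+V_b^*+J$. The change of
variables $Z=\sqrt2\pi z$ transforms $\sigma_*\Delta+V_b^*$ into $\mc A$,
so that $\mf e(0)=\mf e_*$. In regime (S), set $J=0$ and $\mf e(0)=0$.

\begin{lemma}\label{upper}
Let $s=n^{-1/3}$ and
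$\mc W=n^{-1/3}J(u/s)+\frac{c_0}2n^{3/5}\|\zeta\|^2$. In both regimes,
\[
\limsup_{n\to\infty}n^{1/3}\big\{\Lambda[\mc G_b+\mc W]-\Lambda^0\big\}
\le\mf e(J).
\]
\end{lemma}

\begin{proof}
We write the proof in regime (C). In regime (S) the same argument
applies with $\Theta=0$ and $\Phi=0$.

\emph{Step 1: symmetrization.} Fix a small $\e>0$. Let $\beta$ be a
smooth non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Define
\[
\Theta=-\frac{nb}\sigma\,\beta(\e|u|/s)\,\beta(\|H_2\|/s)\,
\av{(DH_1)^2H_2}.
\]
As $ns^3=1$, this is a compactly supported function of $(H_1/s,H_2/s)$
with bounded derivatives. Let $n\vartheta$ be its gradient in $H$ for the
scalar product $\av{fg}$. Then $F=\vartheta^2-2b\vartheta$ is a weight of
size $O(s^2)$, and $\nabla_x\Theta=-\xi_x\vartheta_x/n+O(n^{-3})$.

Both $\xi_x$ and $\nabla_x\Theta$ change sign under $\eta\mapsto\eta^x$.
Hence, in the quadratic form of $e^{-\Theta}\mc G_be^\Theta$, the factor
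$\exp(b\xi_x/n+\nabla_x\Theta)$ may be replaced by the hyperbolic cosine
of the same argument. We bound $2f(\eta)f(\eta^x)$ by
$f(\eta)^2+f(\eta^x)^2$ in the term multiplied by $\cosh-1$, and obtain
\[
\nu(fe^{-\Theta}\mc G_be^\Theta f)\le\nu(f\mc G_0f)
+\nu\big(f^2\{n\av{aF}+C/n\}\big).
\]
Taking for $e^\Theta f$ the principal eigenfunction, we get
\[
\Lambda[\mc G_b+\mc W]\le\Lambda[\tilde{\mc G}]+C/n,\qquad
\tilde{\mc G}:=\mc G_0+n\av{aF}+\mc W .
\]

We now compute $\mf M(F)$. The function $\Theta$ is invariant under
continuous translations of $(H_1,H_2)$, so
$\av{\vartheta\,DH}=O(n^{-2})$. Moreover, $\vartheta=0$ unless
$|u|\le Cs$, and
\[
\vartheta=-\frac b\sigma\beta(\e|u|/s)\big\{(DH_1)^2-\av{(DH_1)^2}\big\}
+O(s\|\zeta\|).
\]
The expression in braces has squared norm $8\pi^4|u|^4(1+O(n^{-2}))$.
Therefore
\begin{equation}\label{MF}
\begin{split}
\mf M(F)&=\sigma\av{\vartheta^2}+2b\av{(DH_1)^2\vartheta}
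+O(s^3\|\zeta\|+s^5)\\
&=-(g_b-g_0)\,(2\beta-\beta^2)(\e|u|/s)\,|u|^4+O(s^3\|\zeta\|+s^5).
\end{split}
\end{equation}

\emph{Step 2: localization.} Let $h_j=2^jn^{-1/9}$. Let $j_*$ be the
largest $j$ with $h_j^3\le s_2$, where $s_2$ is a small constant chosen
in Step 3. Take smooth functions $\iota_0,\dots,\iota_{j_*+1}$ of
$\|H\|^2$ with $\sum_j\iota_j^2=1$ and derivatives $O(h_j^{-2})$. We
require their supports to lie in $\{\|H\|\le h_0\}$ for $j=0$, in
$\{h_j/4\le\|H\|\le h_j\}$ for $1\le j\le j_*$, and in
$\{\|H\|\ge h_{j_*}/2\}$ for $j=j_*+1$. Since
$\nabla_x\|H\|^2=-2\xi_xH_x/n^2+O(n^{-3})$,
\begin{align*}
\nu(f\tilde{\mc G}f)-\sum_j\nu(\iota_jf\,\tilde{\mc G}\,\iota_jf)
&=\frac{n^2}2\sum_{x,j}\nu\big(f(\eta)f(\eta^x)(\nabla_x\iota_j)^2\big)\\
&\le Cn^{-7/9}\nu(f^2).
\end{align*}
It remains to bound the quadratic form on each support.

\emph{Step 3: the outer regions.} For $j=j_*+1$, Proposition \ref{p2}
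gives the bound $\Lambda^0-cn$, because $n\av{aF}+\mc W=O(n^{3/5})$.

For $1\le j\le j_*$, apply Proposition \ref{p1} at the scale
$s_j=h_j^3$, with $m=0$ and with zero profile and weight. If $s_2$ is
small enough, then on the support of $\iota_j$
\[
\frac{\mc G_0\psi_0^+}{\psi_0^+}+\frac{c_0}2n^{3/5}\|\zeta\|^2
\le\Lambda^0-cn\big\{s_j^{6/5}\|\zeta\|^2+|u|^4\big\}+Cns_j^4
\le\Lambda^0-c'ns_j^{28/15}.
\]
Now $ns_j^{28/15}\ge n^{17/45}$, while the remaining potentials are
$O(n^{1/3})$. By \eqref{amgm}, the form is at most
$\Lambda^0-n^{1/3}$ on these regions.

\emph{Step 4: the central region.} Let $V^\e$ be the limit as
$n\to\infty$ of
\[
V_0(z)-(g_b-g_0)(2\beta-\beta^2)(\e|z|)\,|z|^4+\e|z|^4+J(z).
\]
Let $\mf e_\e$ be the top eigenvalue of $\sigma_*\Delta+V^\e$. Its
eigenfunction $\varphi_\e$ is a positive radial Schwartz function. The
set $\{V^\e\ge\mf e_\e\}$ is compact. Hence, for small $c'>0$, the profile
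$\Phi=\log(\varphi_\e+c')$ satisfies
\[
\sigma_*(\Delta\Phi+|\nabla\Phi|^2)+V^\e
=\frac{\mf e_\e\varphi_\e+c'V^\e}{\varphi_\e+c'}\le\mf e_\e+\e .
\]
Apply Proposition \ref{p1} with $m=0$, this profile and the weight $F$.
In \eqref{MF} we use
$Cs^3\|\zeta\|\le\frac{c_0}2s^{6/5}\|\zeta\|^2+C's^{24/5}$. The errors
$o(1)|z|^4$ are absorbed by the term $\e|z|^4$. For large $n$ this gives
$\tilde{\mc G}\psi^+_\Phi/\psi^+_\Phi\le\Lambda^0+n^{-1/3}(\mf e_\e+2\e)$
on $\B_s$. By \eqref{amgm}, the same bound holds for the form.

Finally, as $\e\downarrow0$ the confining potentials $V^\e$ decrease to
$V^*_b+J$, so $\mf e_\e\to\mf e(J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
If $\gamma=0$, then $\Lambda[\mc G_b]=0$ and there is nothing to prove.
Otherwise, Lemma \ref{upper} gives the upper bound. For the lower bound,
apply Lemma \ref{lower} with $s=n^{-1/3}$, $\Phi=1$ and $\mf e=-\e$.
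Condition \eqref{cond} reads $\e\ge c+e^{c-1}\e$, and it holds for small
$c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3} and Corollary \ref{cor}]
Let $s=n^{-1/3}$, and let $\varphi$ be the normalized ground state of
$\sigma_*\Delta+V_b^*$. For $c'>0$, take a profile $\Phi$ which equals
$\log(\varphi/c')$ where this function is at least $-1$, and is at most
$-1$ elsewhere, with $\{\Phi\ge-1\}$ bounded. Let $\mf e=\mf e_*-\e$. Then
$\mc P_\Phi-\mf e\to\e$ uniformly on $\{\Phi>-1\}$. The function
$(V_b-\mf e)_+$ is supported in a compact set independent of $c'$, on
which $e^{-\Phi}\le Cc'$. Thus \eqref{cond} holds for small $c'$ and $c$,
and large $n$. Lemmata \ref{lower} and \ref{upper} yield the expansion of
$\Lambda_n$.

For any function $\mc W$, the map $t\mapsto\Lambda[\mc L_n+t\mc W]$ is
convex, with derivative $\mss(\mc W)$ at $0$. Therefore
$\mss(\mc W)\le\Lambda[\mc L_n+\mc W]-\Lambda_n$. By Lemma \ref{upper},
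for every $t\in\R$,
\[
\limsup_{n\to\infty}\Big\{t\,\mss\big(J(u/s)\big)
+\frac{c_0}2n^{14/15}\mss(\|\zeta\|^2)\Big\}\le\mf e(tJ)-\mf e(0).
\]
The right-hand side is $t\int J\varphi^2+o(t)$ as $t\to0$. Letting
$t\to0$ from both sides, we see that $\mss(J(u/s))\to\int J\varphi^2$.
This identifies the limit law of
$|Z_n|=(\sqrt2\pi+o(1))|u|/s$. Since $\mss$ is translation invariant,
every limit law of $Z_n$ is rotation invariant. The theorem follows.

The choice $t=0$ shows that $n^{2/3}\mss(\|\zeta\|^2)\to0$. Since
$\eta-\rho=\partial H_1+\partial\zeta$, a summation by parts gives the
corollary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
The function $\gamma\mapsto\Lambda[\mc G_b]/n$ is Lipschitz, uniformly in
$n$. Hence the first assertion follows from the proof of Theorem
\ref{t2}.

For the second one, take a profile such that $\{\Phi\ge-1\}$ is the
annulus on which $1-(|z|^2-3)^2\ge-1$, and such that $\Phi$ equals
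$1-(|z|^2-3)^2$ there. Choose $\theta$ so large that $V_b\ge2$ on this
annulus, and let $\mf e=1$. On $\{-1\le\Phi\le1/2\}$, $|\nabla\Phi|$ is
bounded below. On $\{\Phi\ge1/2\}$, the exponential in \eqref{cond}
vanishes as $\hbar\to0$. So \eqref{cond} holds for small $c$ and small
$\hbar$.

Fix $s\le s_1$ so small that $\gamma'=\pi^2(1+\theta s^2)/\sigma$ is less
than $\gamma$ for large $n$. By Lemma \ref{lower}, the function
$\gamma\mapsto\Lambda[\mc G_b]+n\sigma\gamma$ is at least $ns^4-C$ at
$\gamma'$. It is convex and vanishes at $0$, so the same bound holds at
$\gamma$.
\end{proof}

\section{Logarithmic Sobolev inequality and macroscopic profiles}
\label{sec:lsi}

In this section we prove Proposition \ref{p2}. For a measurable
$\varrho:\T\to[0,1]$ with mean $\rho_*$, let
\[
\mc I(\varrho)=\sup_{w\in C^\infty(\T)}\int_\T\{-\varrho w'-\chi(\varrho)w^2\},
\qquad v(\varrho)=\int_\T(\varrho-\rho_*)^2 .
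\]
The first lemma rules out a transition before the linear instability.
Its proof uses a classical Riccati estimate for the lowest eigenvalue of
Hill's equation; see \cite{MW}.

\begin{lemma}\label{hill}
If $\varrho$ is not constant, then
$\mc I(\varrho)>\pi^2v(\varrho)/\sigma_*$.
\end{lemma}

\begin{proof}
Let $U=2\pi^2(\varrho-\rho_*)/\rho_*$. Let $\mf l$ be the top eigenvalue
of $d^2/dy^2+U$ on $\T$, and let $w_1$ be the logarithmic derivative of
its positive eigenfunction. Then $\int w_1=0$ and
$w_1'+w_1^2+U=\mf l$, so that $\mf l=\int w_1^2$. By Wirtinger's
inequality,
\[
\int U^2=\int(w_1')^2+\int(w_1^2-\mf l)^2>4\pi^2\mf l .
\]
The inequality is strict because $w_1^2$ is constant only if $U=0$. Hence
\[
-\int\varrho(w_1'+w_1^2)=\int\varrho U-\rho_*\mf l>\pi^2v(\varrho)/\rho_*.
\]
The same argument for $1-\varrho$ provides $w_2$ such that
$-\int(1-\varrho)(w_2'+w_2^2)>\pi^2v(\varrho)/(1-\rho_*)$. Add the two
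inequalities and use
\[
\chi(\varrho)(w_1-w_2)^2\le\varrho w_1^2+(1-\varrho)w_2^2 .
\]
The lemma follows by approximating the Lipschitz function $w_1-w_2$ by
smooth ones.
\end{proof}

We use the logarithmic Sobolev inequality of \cite{Yau,LY}: there is a
universal $C$ such that, if $\nu'$ is the uniform measure on the
configurations of an interval of length $\ell$ with a given number of
particles, then
\begin{equation}\label{lsi}
\nu'\big(f^2\log\{f^2/\nu'(f^2)\}\big)\le
C\ell^2\sum_x\nu'\big((\nabla_xf)^2\big).
\end{equation}

By linear interpolation, we regard $H$ as an element of the compact set
$\mc C\subset C(\T)$ of $1$-Lipschitz functions with mean zero. For
$H\in\mc C$, put $\varrho_H=\rho_*+H'$.

\begin{lemma}\label{repl}
Let $\nu(f_n^2)=1$ and $-\nu(f_nL_0f_n)\le Cn$. Suppose that the law of
$H$ under $f_n^2\nu$ converges to $\mathbb Q$. Then, for every continuous
map $F:\mc C\to C(\T)$,
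\begin{gather}
\lim_n\nu\big(f_n^2\av{aF(H)}\big)
=\int\mathbb Q(dH)\int_\T\chi(\varrho_H)F(H),\label{r1}\\
\liminf_n-n^{-1}\nu(f_nL_0f_n)\ge\int\mathbb Q(dH)\,\mc I(\varrho_H).
\label{r2}
\end{gather}
\end{lemma}

\begin{proof}
As in \cite[Section 4]{CLT}, we condition on particle numbers. Divide
$\T_n$ into $K$ intervals $I_j$ of length $n/K+O(1)$, and let $\rho_j$ be
the empirical density in $I_j$. Given $(\rho_j)$, the measure $\nu$ is a
product of uniform measures. By \eqref{lsi} and tensorization, the
averaged conditional entropy of $f_n^2\nu$ with respect to $\nu$ is at
most $Cn/K^2$.

Let $F_j$ be bounded functions of $(\rho_i)_{i\le K}$, and
\[
X=\sum_jF_j\sum_{x\in I_j}\{a_x-\chi(\rho_j)\}.
\]
The conditional mean of $X$ is $O(K)$, and a transposition within an
interval changes $X$ by $O(1)$. By Azuma's inequality, $X$ is
conditionally sub-Gaussian with variance $Cn$. The entropy inequality
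gives $|\nu(f_n^2X)|\le C(K+n/K)$.

The densities $\rho_j$ determine $H$ up to $C/K$. Hence $F(H)$ is
uniformly within $o_K(1)$ of step functions $(F_j)$ of the above form.
Moreover, the $\rho_j$ are increments of $H$, which pass to the limit.
Letting $n\to\infty$ and then $K\to\infty$, Lebesgue's differentiation
theorem yields \eqref{r1}.

Next, let $w=\sum_i\alpha_i(H)w_i$ be a finite sum, with
$w_i\in C^\infty(\T)$ and $\alpha_i$ Lipschitz on $\mc C$ for the $L^2$
norm. An exchange modifies $\alpha_i$ by $O(n^{-3/2})$. Apply
\eqref{amgm} with $t_x=\xi_x\{w_x(\eta)+w_x(\eta^x)\}/(2n)$. This gives
\[
n^{-1}\nu(f_nL_0f_n)\le
\nu\big(f_n^2\{\av{\eta\,\partial w}+\av{aw^2}\}\big)+O(n^{-1/2}).
\]
By \eqref{r1}, the left-hand side of \eqref{r2} is at least
$\int\mathbb Q(dH)\int\{-\varrho_Hw'-\chi(\varrho_H)w^2\}$. By bounded
approximation, the $\alpha_i$ may be replaced by the indicators of any
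measurable partition of $\mc C$. We may thus take the maximum over
finitely many $w_i$ inside the $\mathbb Q$-integral. Monotone convergence
along a dense sequence $(w_i)$, with $w_1=0$, gives \eqref{r2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Let $\gamma_*=\lim\gamma$. If the assertion fails, there are, along a
subsequence, normalized functions $f_n$ supported in $\{\|H\|\ge h\}$
such that $\liminf n^{-1}\nu(f_n\mc G_0f_n)\ge-\sigma_*\gamma_*$. Then
$-\nu(f_nL_0f_n)\le Cn$, and Lemma \ref{repl} applies along a further
subsequence. Since $\int\chi(\varrho)=\sigma_*-v(\varrho)$,
\[
\limsup_nn^{-1}\nu(f_n\mc G_0f_n)\le-\sigma_*\gamma_*
-\int\mathbb Q(dH)\big\{\mc I(\varrho_H)-\gamma_*v(\varrho_H)\big\}.
\]
The profile $\varrho_H$ is $\mathbb Q$-a.s.\ non-constant. By Lemma
\ref{hill} the last integral is positive, which is a contradiction.
\end{proof}

\section{Proof of Proposition \ref{p1}}\label{sec:tilt}

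The proof has four steps. We put a polynomial $\mc K$ in normal form. We
then build a tilt for which $\mc G_m\psi/\psi$ equals $n\mc K$ up to a
bounded term. We evaluate these two terms, and finally remove the
remaining dependence on the local variables $a_x$. Throughout, $s$ is
small.

\subsection{A normal form}
Fourier modes are indexed by $-n/2<k\le n/2$, and are added modulo $n$.
Let $|f|_A=\sum_k|\hat f_k|$, which is an algebra norm. Splitting the sum
at $|k|=\|\partial f\|/\|f\|$, we get
\begin{equation}\label{interp}
|f|_A\le C\|f\|^{1/2}\|\partial f\|^{1/2}\qquad\text{if }\av f=0 .
\end{equation}
Let $\kappa_k=4n^2\sin^2(\pi k/n)$ be the symbol of $-\Delta_n$. For
$k\ne0$, put $\omega_k=0$ if $k$ is a slow mode, and
$\omega_k=(\kappa_k^2-4\sigma\gamma\kappa_k)^{1/2}$ otherwise. In the
second case $ck^2\le\omega_k\le Ck^2$. Define the Fourier multipliers
\[
U_k=\frac{\omega_k/\kappa_k-1}{2\gamma},\qquad
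B_k=\Big(\frac1\gamma+U_k\Big)^{-1}=\frac{2\gamma\kappa_k}{\kappa_k+\omega_k}.
\]
Then $U_k=O(k^{-2})$, and $B_k$ and $1/B_k$ are bounded. On the slow
modes $B_k=2\gamma$. On the others $B_k=(\kappa_k-\omega_k)/(2\sigma)$.

For functions $p,q$ on $\T_n$ with mean zero, let
\[
\mc K(p,q)=\av{\partial p\,\partial q}-\av{\chi(\rho+\partial q)\,MR(p)},
\qquad R(p)=\gamma+2mp-p^2 .
\]
Write $p=p_1+p_\perp$, where $p_1$ is the projection on the slow space.
A \emph{form} of degree $j$ is a real polynomial
$\sum_{k_1+\dots+k_j=0}t(k_1,\dots,k_j)\hat p_{k_1}\cdots\hat p_{k_j}$
with a symmetric symbol $t$. We call it \emph{smoothing} if
$|t|\le C/\max_ik_i^2$. A prime on a functional of $p$ or $H$ denotes its
gradient among mean-zero functions, for the scalar product $\av{fg}$.

If $\mc U$ is smoothing, then $\mc U'$, $\partial\,\mc U'$ and
$\Delta_n\mc U'$ are polynomial maps with bounded symbols. We use Young's
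inequality for such maps. For a multilinear term, the norm $|\cdot|_A$ is
bounded by the product of the norms $|\cdot|_A$ of its arguments. To
bound its norm $\|\cdot\|$, one argument may be measured in $\|\cdot\|$.
To bound a single Fourier coefficient, two arguments may be.

\begin{lemma}\label{nf}
There are smoothing forms $\mc U_j$ of degree $j$, $2\le j\le30$, with
$\mc U_2'(p)=Up$, such that $\mc U=\sum_j\mc U_j$ satisfies, for
$|p|_A\le1$,
\[
\mc K(p,\mc U'(p))=-\sigma\gamma+s^4V_m\Big(\frac{p_1}{2\gamma s}\Big)
+O\big(s^4\|p_1\|^2+s^2\|p_1\|^4+\|p_1\|^6+|p|_A^{31}\big).
\]
\end{lemma}

\begin{proof}
Since $\av{\partial p\,\partial q}=-\av{p\,\Delta_nq}$, the left-hand side
is a sum of forms with bounded symbols. Its constant term is
$-\sigma\gamma$ and its linear term vanishes. Its quadratic term is
\[
\sum_k(\sigma+\kappa_kU_k+\gamma\kappa_kU_k^2)|\hat p_k|^2
=\Big(\sigma-\frac{\kappa_1}{4\gamma}\Big)\|p_1\|^2 .
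\]
This agrees with the quadratic part of $V_m$, up to $O(s^4\|p_1\|^2)$.

For $j\ge3$, the term of degree $j$ is
\[
\av{\mc U_j'(p)\,(\omega+2m\varsigma D)p}+\mc K_j(p),
\]
where $\mc K_j$ depends only on $\mc U_2,\dots,\mc U_{j-1}$. The first
summand multiplies the symbol of $\mc U_j$ by a number whose real part is
$\sum_i\omega_{k_i}$. This is at least $c\max_ik_i^2$, unless all the
$k_i$ are slow. We let the symbol of $\mc U_j$ vanish in the latter case,
and otherwise choose it so as to cancel that of $\mc K_j$. Then $\mc U_j$
is smoothing and only $\mc K_j(p_1)$ remains. For large $n$, this is a
multiple of $\|p_1\|^j$, and it is zero for odd $j$.

It remains to compute $\mc K_4(p_1)$ in regime (C). Only the modes $\pm1$
and $\pm2$ are involved. Up to an error $O(s^2)$ in the coefficients, we
may replace sums by integrals and set $4\sigma\gamma=k^2$, where now
$k=2\pi$. Let $r=\omega_2/\kappa_2=\sqrt3/2$. The cubic part of $\mc K$ is
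$\int\{\varsigma q'p^2+2m(q')^2p\}$. Take
$p=P\cos ky+\alpha_1\cos2ky+\alpha_2\sin2ky$ and $q=Up$. The part of this
integral which is linear in $(\alpha_1,\alpha_2)$ is
\[
P^2\Big\{-\frac{mk^2(4r-3)}{8\gamma^2}\,\alpha_1
+\frac{\varsigma kr}{4\gamma}\,\alpha_2\Big\}.
\]
Dividing by $-\omega_2=-4k^2r$, we find that at $p=P\cos ky$ the function
$q_3=\mc U_3'(p)$ equals $2t_1\cos2ky+2t_2\sin2ky$, where
\[
t_1=\frac{mP^2(1-r)}{8\gamma^2},\qquad t_2=-\frac{\varsigma P^2}{16\gamma k}.
\]
With $q_2=-p/(2\gamma)$, and using $4\sigma+\varsigma^2=1$,
\begin{align*}
\mc K_4(p)&=\int\big\{-(q_2')^2p^2+q_3'(\varsigma p^2+4mq_2'p)
+\gamma(q_3')^2\big\}\\
&=-\frac{k^2P^4}{32\gamma^2}+\varsigma kP^2t_2-\frac{2mk^2P^2}\gamma t_1
+8\gamma k^2(t_1^2+t_2^2)
=-\frac{P^4}{32\gamma}\Big(1+\frac{4\sigma m^2}\gamma\Big).
\end{align*}
As $P^2=2\|p_1\|^2$ and $\gamma=\pi^2/\sigma$, this is
$-g_m\|p_1/2\gamma\|^4$.
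\end{proof}

\subsection{The tilt}
Let $G$ be the solution, near the origin, of the Riccati equation
\[
G''=R(G'),\qquad G(0)=G'(0)=0 .
\]
Since $\gamma\ne0$, $G'$ has an analytic inverse $I$ near $0$. Let $G^*$
be a primitive of $I$. For $|\delta|\le s^{6/5}$, define
\[
\mc V(p)=-s^3\Phi\Big(\frac{p_1}{2\gamma s}\Big)
-\frac\delta2\av{p_\perp\,\omega^{-1}p_\perp},\qquad
\mc T(p)=\av{G^*(p)}+\mc U(p)+\mc V(p).
\]
Let $\Pi f=f-\av f$ and $q=\mc U'(p)+\mc V'(p)$. Then
$\mc T'(p)=\Pi I(p)+q$ and $\mc T'(0)=0$. In the operator norm associated
with $|\cdot|_A$, we have $\mc T''(p)=B^{-1}+O(|p|_A+s)$. By the
contraction principle, the equation
\begin{equation}\label{leg}
H=\mc T'(p)
\end{equation}
has a unique small solution $p=p(H)$ when $|H|_A$ is less than a fixed
constant, and $|p|_A\le C|H|_A$. By \eqref{interp}, this covers $\B_s$ and
its neighbors, and there $|p|_A\le Cs^{1/6}$. Set
\[
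\mc S(H)=\av{pH}-\mc T(p),\qquad\text{so that }\mc S'(H)=p .
\]
Let $\psi=e^{n\mc S(H)}$ wherever this is defined, and $\psi=1$ elsewhere.

The function $y=I(p)$ differs from $H-q$ by a constant, and $\Delta_nq$ is
bounded. Hence $\partial y$ and $\partial p$ are bounded. The nonlinear
part of $\mc T'-\mc V'$ starts at degree two, and the slow component of
$\mc V'$ is $O(\min\{s^2,s\|p_1\|\})$. Projecting \eqref{leg}, we thus
obtain, on $\B_s$, $\|p\|\le C\|H\|$, $\|p_1\|\le C(|u|+\|\zeta\|^2)$ and
\begin{equation}\label{pH}
\|p_1-2\gamma H_1\|\le C(\|H\|^2+s^2),\quad
\|\zeta-B^{-1}p_\perp\|\le C(|u|^2+s^{1/6}\|p_\perp\|).
\end{equation}

Let $\mc J=\mc T''(p)^{-1}$ be the derivative of $p$ with respect to $H$.
Define $\tau_x$ by $(\mc Jd_x)_x=R(p_x)+\tau_x/n$. Since $I'=1/R$,
substitution in $\mc T''(p)\mc Jd_x=d_x$ gives
\begin{equation}\label{tau}
\tau_x=R(p_x)\Big\{-1+\Big(\mc J\Big[\Pi\frac1{R(p)}
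-(\mc U+\mc V)''(p)\,nd_x\Big]\Big)_x\Big\}.
\end{equation}
The Fourier coefficients of $nd_x$ are bounded by one, and
$\sum k^{-2}<\infty$. Therefore $(\mc U+\mc V)''(p)\,nd_x$ is bounded and
Lipschitz in $p$ for the norm $|\cdot|_A$. So is $\tau_x$.

\begin{lemma}\label{ident}
On $\B_s$, $\ \mc G_m\psi/\psi=n\mc K(p,q)+\av{a\tau}+O(1/n)$.
\end{lemma}

\begin{proof}
Let $p(t)=p(H-t\xi_xd_x/n)$. Then
$\nabla_x\log\psi=-(\xi_x/n)\int_0^1p_x(t)\,dt$. Since $|d_x|_A\le1$,
\[
\dot p_x(t)=-\frac{\xi_x}n\Big\{R(p_x(t))+\frac{\tau_x}n+O(n^{-2})\Big\}.
\]
Comparing with the Riccati equation, we find that
\[
\nabla_x\log\psi=G(y_x-\xi_x/n)-G(y_x)+a_x\tau_xn^{-3}+O(n^{-4}).
\]
The function $Y(t)=e^{G(t)-mt}$ solves $Y''=(\gamma+m^2)Y$. Hence, for
$\xi_x=\pm1$,
\[
\frac{Y(y_x-\xi_x/n)}{Y(y_x)}=1+\frac{\gamma+m^2}{2n^2}
-\frac{\xi_x}n(p_x-m)\Big(1+\frac{\gamma+m^2}{6n^2}\Big)+O(n^{-4}).
\]
Insert this in \eqref{Gm}. The terms proportional to $\sum_xa_x$ cancel.
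As $-\sum_x\xi_xp_x=-\av{\partial H\,\partial p}$ is bounded, we are left
with
\[
\mc G_m\psi/\psi=-n\av{\partial H\,\partial p}+\av{a\tau}+O(1/n).
\]
By the trapezoidal rule, $\partial p=\{MR(p)+O(n^{-2})\}\,\partial y$,
where $\partial y=\partial H-\partial q$. By \eqref{binary},
\[
\partial H\,\partial y=\chi(\rho+\partial q)+(\varsigma-\partial q)\,\partial y .
\]
Multiply by $MR(p)$ and average. This yields
\[
\av{\partial H\,\partial p}=\av{\chi(\rho+\partial q)MR(p)}
+\av{(\varsigma-\partial q)\partial p}+O(n^{-2}),
\]
which is $-\mc K(p,q)+O(n^{-2})$.
\end{proof}

\subsection{Evaluation of the two terms}
All errors will be bounded by a multiple of
\[
\mc E=s^{1/10}\big(s^{6/5}\|\zeta\|^2+s^4+|u|^4\big).
\]
Recall that $1/n\le s^3$ and that $|u|,\|\zeta\|\le s^{1/3}$ on $\B_s$. By
Young's inequality, the quantities
\[
s^{4/3}\|\zeta\|^2,\quad s^3\|\zeta\|,\quad s^2|u|\|\zeta\|,\quad
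s^{6/5}|u|^2\|\zeta\|,\quad |u|^3\|\zeta\|^2,\quad s^{25/6},
\]
and $s^j|u|^{5-j}$, $0\le j\le5$, are all $O(\mc E)$. By \eqref{pH}, the
same is true with $\|p_\perp\|$ in place of $\|\zeta\|$. Define
\[
F^\tau=\tau^0+2\gamma\,\mathsf TH_1
+s\sum_{i,j}\partial_{ij}\Phi(u/s)\,e_ie_j,\qquad
\tau^0=-\gamma+\sum_{k\ne0}(B_k-\gamma),
\]
where $\mathsf T$ is a bounded Fourier multiplier, specified in the proof
below.

\begin{lemma}\label{eval}
On $\B_s$,
\begin{gather*}
\mc K(p,q)=-\sigma\gamma+s^4\{\sigma|\nabla\Phi|^2+V_m\}(u/s)
-\delta\|p_\perp\|^2+O(\mc E),\\
\av{|\tau-F^\tau|}/n=O(\mc E).
\end{gather*}
\end{lemma}

\begin{proof}
Let $w=\mc V'(p)=w_1-\delta\omega^{-1}p_\perp$, where
$w_1=-(s^2/2\gamma)\nabla\Phi(p_1/2\gamma s)$. Since $\mc K$ is quadratic
in $q$,
\[
\mc K(p,q)-\mc K(p,\mc U'(p))=\av{w\,(\omega+2m\varsigma D)p}
+\av{\partial w\,\mc Q(p)}+\av{(\partial w)^2MR(p)} .
\]
Here $\mc Q$ is a polynomial map with bounded symbols, all of whose terms
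have degree at least two.

As $\Phi$ is radial, $w$ is obtained from $p$ by a real even multiplier.
Hence $\av{w\,Dp}=0$, and the first term equals $-\delta\|p_\perp\|^2$.

Next, $\|\mc Q(p)\|\le C(\|p_1\|^2+s^{1/6}\|p_\perp\|)$. The quadratic part
of $\mc Q(p_1)$ has no slow component, so the slow component of
$\mc Q(p)$ is $O(\|p_1\|^3+\|p\|\|p_\perp\|)$. The second term is therefore
bounded by
\[
Cs^{6/5}\|p_\perp\|\big(\|p_1\|^2+s^{1/6}\|p_\perp\|\big)
+Cs^2\big(\|p_1\|^3+\|p\|\|p_\perp\|\big)=O(\mc E).
\]

The third term is $\gamma\kappa_1\|w_1\|^2+O(\mc E)$, and
$\gamma\kappa_1\|w_1\|^2=s^4\sigma|\nabla\Phi|^2+O(s^6)$. The error in
Lemma \ref{nf} is $O(\mc E)$, because $|p|_A^{31}\le Cs^5$. By \eqref{pH},
replacing $p_1/2\gamma$ by $u$ in $V_m$ and $\nabla\Phi$ also costs
$O(\mc E)$. This proves the first assertion.

For the second one, start with $\mc V=0$. Then \eqref{tau} is an analytic
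function of $p$ which commutes with translations. Its value at $p=0$ is
$n(Bd_x)_x-n\gamma=\tau^0$. Its differential at $0$ commutes with
translations and is bounded from $|\cdot|_A$ to the supremum norm. It is
thus a Fourier multiplier $\mathsf T$ with bounded symbol. The remainder
is $O(|p|_A^2)$, which is $O(\|p_1\|^2+\|p_\perp\|)$ by \eqref{interp}.

The operator $\mc V''$ has norm $O(s)$, and $|\mc V''nd_x|_A=O(s)$. By
\eqref{tau}, it modifies $\tau_x$ by
$-n(B\mc V''Bd_x)_x+O(s|p|_A+s^2)$. This equals
\[
s\sum_{i,j}\partial_{ij}\Phi(p_1/2\gamma s)\,e_i(x)e_j(x)+O(s^{7/6}).
\]
Since $\|\mathsf Tp_\perp\|\le C\|p_\perp\|$, \eqref{pH} gives
$\av{|\tau-F^\tau|}\le C(s^{7/6}+|u|^2+\|\zeta\|)$.
\end{proof}

\subsection{Replacement of the local variables}

\begin{lemma}\label{weight}
Let $F$ be a weight of size $A$, where $A=O(s^2)$ if $m=0$, and
$A=O(1/n)$ otherwise. Let $\Xi=\frac n2\av{\zeta^2F}$. Then, on $\B_s$,
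\[
\frac{\mc G_m(\psi e^{-\Xi})}{n\psi e^{-\Xi}}
=\frac{\mc G_m\psi}{n\psi}-\av{aF}+\mf M(F)+O(\mc E).
\]
\end{lemma}

\begin{proof}
Write $\Xi'=n\mf g$. Then $\mf g$ is the sum of two terms. The first is
the projection of $\zeta F$ on the non-slow modes $k\ne0$. The second
comes from differentiating $F$; it involves only the modes $\pm1,\pm2$,
and is $O(A\|\zeta\|^2/s)$. An exchange modifies $H_1$ and $H_2$ by
$O(n^{-2})$. By Taylor's formula,
\[
\nabla_x\Xi=-\frac{\xi_x}n\mf g_x+\frac{a_x}{n^2}
\Big\{F_x+O\Big(\frac An\Big[1+\frac{|H|_A}s+\frac{\|\zeta\|^2}{s^2}\Big]\Big)\Big\}.
\]
The last error inside the braces is $O(\mc E)$, and so is
$A\|H\|\|\zeta\|^2/s$. Summing over $x$,
\[
n^{-1}L_0\Xi=\av{\zeta F\Delta_n\zeta}+\av{aF}+O(\mc E).
\]
By the discrete Leibniz rule,
$\av{\zeta F\Delta_n\zeta}=\frac12\av{\zeta^2\Delta_nF}
-\av{(\partial\zeta)^2MF}$. By \eqref{binary},
\[
(\partial\zeta)^2=\sigma+\varsigma\,\partial H-(\partial H_1)^2
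-2\,\partial H_1\,\partial\zeta .
\]
After a summation by parts, the last term contributes
$O(A|u|\|\zeta\|)$. Hence $n^{-1}L_0\Xi=\av{aF}-\mf M(F)+O(\mc E)$.

The vector $\tilde{\mf g}_x=n|\nabla_x\Xi|$ satisfies
$\|\tilde{\mf g}\|\le CA(\|\zeta\|+\|\zeta\|^2/s+1/n)$. Also,
$|m\xi_x/n+\nabla_x\log\psi|\le C(|m|+|p_x|+1/n)/n$. By \eqref{Gm},
multiplying $\psi$ by $e^{-\Xi}$ therefore changes
$\mc G_m\psi/(n\psi)$ by
\[
-n^{-1}L_0\Xi+O\big(\{|m|+\|H\|+1/n\}\|\tilde{\mf g}\|
+\|\tilde{\mf g}\|^2\big).
\]
Under the assumption on $A$, the error is $O(\mc E)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
The function $F^\tau/n$ is a weight of size $O(1/n)$. Let
$\psi^\pm_\Phi=\psi e^{-\Xi}$, where $\psi$ is built with
$\delta=\pm s^{6/5}$, and $\Xi$ with the weight $F+F^\tau/n$. We have
$\av{\mathsf TH_1}=0$ and $\av{e_ie_j}=\delta_{ij}$. Therefore
\[
\mf M(F^\tau/n)=\sigma\tau^0/n+s^4\hbar\sigma\Delta\Phi(u/s)+O(\mc E).
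\]
For the non-slow modes,
$\sigma(B_k-\gamma)=(\kappa_k-\omega_k)/2-\sigma\gamma$. This is a smooth
function of $1/\kappa_k$ which vanishes at $0$, and
$1/\kappa_k=(2\pi k)^{-2}+O(n^{-2})$. For the slow modes,
$\sigma(B_k-\gamma)=\pi^2+O(s^2)$. Hence, in both regimes,
$-n\sigma\gamma+\sigma\tau^0=\Lambda^0+O(s^2)$.

By Lemmata \ref{ident}, \ref{eval} and \ref{weight}, the expression in
braces in \eqref{main} is equal to $\mp s^{6/5}\|p_\perp\|^2+O(\mc E)$. By
\eqref{pH}, $\|p_\perp\|^2\ge2c_0\|\zeta\|^2-C|u|^4$, where $c_0>0$ depends
only on $\inf_k|B_k|$. This proves \eqref{main} for small $s$.

Let now $F=0$, so that $|\Xi|\le C\|\zeta\|^2\le Cs^{2/3}$. Interpolate
linearly between the two functionals $\mc V$ which define $\psi_0^+$ and
$\psi^-_\Phi$. Denote by $p^t$, $0\le t\le1$, the corresponding solutions
of \eqref{leg}. As $p^t$ is a critical point of $\av{pH}-\mc T(p)$, we
have $\partial_t\mc S=-(\partial_t\mc V)(p^t)$. Thus
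\begin{equation}\label{env}
\mf D=\int_0^1\Big\{\Phi\Big(\frac{p^t_1}{2\gamma s}\Big)
-s^{-9/5}\av{p^t_\perp\,\omega^{-1}p^t_\perp}\Big\}dt+O(s^{2/3}).
\end{equation}
Since $\partial p^t$ is bounded, the Schwarz inequality gives
\[
c\|p^t_\perp\|^4\le\av{p^t_\perp\,\omega^{-1}p^t_\perp}\le C\|p^t_\perp\|^2 .
\]
Assertion (ii) follows from the upper bound, \eqref{env} and \eqref{pH}.
If $\mf D\ge0$, the integrand in \eqref{env} is at least $-1$ for some
$t$. For this $t$, $\|p_1^t\|\le Cs$ and $\|p^t_\perp\|\le Cs^{9/20}$.
Assertion (i) then follows from \eqref{pH}.
\end{proof}

\end{document}
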